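\documentclass[11pt]{article}
\usepackage{amsfonts,amsthm,amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cP}{\mathsf P}
\newcommand{\BPP}{\mathsf{BPP}}
\newcommand{\BQP}{\mathsf{BQP}}
\newcommand{\pP}{\mathsf{PromiseP}}
\newcommand{\pBPP}{\mathsf{PromiseBPP}}
\newcommand{\pBQP}{\mathsf{PromiseBQP}}
\newcommand{\Sim}{\mathsf{Sim}}
\DeclareMathOperator{\DT}{DT}

\title{{\bf The random oracle hypothesis for BPP and BQP\\ via large deviations}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\renewcommand{\thefootnote}{}
\footnotetext{2020 \emph{Mathematics Subject Classification}: 68Q12, 68Q15, 60E15.}
\footnotetext{\emph{Key words and phrases}: random oracle, quantum query complexity,
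Aaronson--Ambainis conjecture, fractional certificates, large deviations.}

\begin{abstract}
\noindent We prove that $\pBPP=\pBQP$ relative to a random oracle if and only if
the two classes are equal without an oracle. In particular, a random oracle
separation of $\BPP$ from $\BQP$, as asked for by Fortnow and Rogers, would
separate the unrelativized promise classes. Unconditionally, superposition
queries to a random oracle can be replaced by classical ones, for every decision
problem and on all of its instances. Earlier simulations were correct on most
instances only. Starting from Turturean's certificate inequality, we show that a
deviation of probability $2^{-k}$ of a bounded polynomial of degree $d$ shows up
in its mean on a subcube of codimension polynomial in $d$ and $k$. This improves
exponentially the dependence on the error probability in the Aaronson--Ambainis
simulation theorem.
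\end{abstract}

\section{Introduction and known results}

When Bernstein and Vazirani \cite{BV} introduced the class $\BQP$, they also built
an oracle which separates it from $\BPP$. Their oracle has a rigid algebraic
structure. Fortnow and Rogers \cite{FR} asked whether an oracle $O$ whose bits are
independent fair coin tosses separates the two classes as well. Since
$\cP^O=\BPP^O$ almost surely \cite{BG}, their question is whether
$\cP^O\neq\BQP^O$ almost surely. For search problems, Yamakawa and Zhandry
\cite{YZ} did find such a separation.

For decision problems, Aaronson and Ambainis \cite{AA} expected the opposite
behaviour. They conjectured that every bounded polynomial of low degree has an
influential variable, and deduced from this that quantum query algorithms can be
simulated classically on most inputs. Their conjecture was recently proved by
Turturean \cite{Tu} (see \cite{BDST2,HMP} for shorter accounts). Together with
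work of Blanc, Docter, Strassle and Tan \cite{BDST1}, this ties the question of
Fortnow and Rogers to the unrelativized one, provided that the classical
algorithm may fail on a small fraction of the instances.

The purpose of this article is to remove that proviso. We first describe the known
results more exactly, and state the two problems which they leave.

We write $\Omega_n=\{0,1\}^n$, and $\PP$ and $\E$ refer to the uniform measure.
Decision trees have real numbers at their leaves. An oracle is a function
$O\colon\{0,1\}^*\to\{0,1\}$, and the set of oracles carries the uniform product
measure.

\bigskip

\noindent{\bf The query problem.} For $d\in\mathbb N$ and $0<\eps,\delta\le1$ let
$\DT(d,\eps,\delta)$ be the least $N$ with the following property: for every $n$
and every $f\colon\Omega_n\to[0,1]$ of degree at most $d$ there is a decision tree
$g$ of depth at most $N$ such that
\[
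\PP\big(|f-g|>\eps\big)\le\delta .
\]
The junta theorem of Dinur, Friedgut, Kindler and O'Donnell \cite{DFKO} gives a
bound exponential in $d$. By \cite{AA} and \cite{Tu} there is an absolute
constant $c$ with
\begin{equation}\label{known}
\DT(d,\eps,\delta)\le\Big(\frac{2d}{\eps\delta}\Big)^{c}.
\end{equation}
There is a parallel statement for a partial Boolean function with quantum query
complexity $Q$ whose domain has density $\sigma$. Huffstutler, Miloschewsky and
Podder \cite{HMP} compute such a function on all but a fraction $\alpha$ of its
domain with
\begin{equation}\label{knownpartial}
O\big(Q^6(\alpha\sigma)^{-2}\big)
\end{equation}
classical queries. Both bounds become exponential when the error probability or
the density is exponentially small. Repetition does not help, because the error
depends on the input and not on the coins of the algorithm.

\begin{problem}\label{P1}
Is $\DT(d,\eps,\delta)$ bounded by a polynomial in $d$, $1/\eps$ and
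$\log(1/\delta)$?
\end{problem}

\noindent The answer is yes. Theorem \ref{tree} gives
\[
\DT(d,\eps,2^{-k})=O\big(d^8k^3\eps^{-5}\big),
\]
and Corollary \ref{partial} is the corresponding improvement of
\eqref{knownpartial}.

\bigskip

\noindent{\bf The random oracle problem.} It is well known that a separation
without an oracle survives the addition of a random one \cite{BG,FR}. In the other
direction, \cite{AA} and \cite{Tu} give
\begin{equation}\label{AAimp}
\cP=\cP^{\#\cP}\quad\Longrightarrow\quad
\BQP^O\subset\mathsf{HeurP}^O\ \text{ almost surely},
\end{equation}
where the prefix $\mathsf{Heur}$ allows wrong answers on a fraction $o(1)$ of the
instances of each length. The hypothesis was weakened in \cite{BDST1}; combined
with \cite{Tu}, that result reads
\begin{equation}\label{BDSTimp}
\pBPP=\pBQP\ \Longrightarrow\
\pBQP^O\subset\mathsf{PromiseHeurBPP}^O\ \text{ a.s.}
\end{equation}
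As is pointed out in the introduction of \cite{BDST2}, this is only an approximate
converse. It does not exclude an unconditional proof of $\cP^O\ne\BQP^O$ in which
the hard instances are rare and depend on the oracle.

\begin{problem}\label{P2}
Do \eqref{AAimp} and \eqref{BDSTimp} hold in the worst case? That is, does
$\pBPP=\pBQP$ have the same truth value with and without a random oracle?
\end{problem}

\noindent Theorem \ref{main} answers this in the affirmative. For languages it
places the statement $\cP^O\neq\BQP^O$ between $\BPP\neq\BQP$ and
$\pBPP\neq\pBQP$ (Corollary \ref{languages}). We do not know whether these last
two statements are equivalent.

\bigskip

What has to change in the known simulations? The algorithm of \cite{AA} stops as
soon as the variance is small, and then relies on Chebyshev's inequality. Neither
a small variance nor small influences give exponentially small tails (Theorem
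\ref{limits}). We use a stronger stopping condition, namely that the mean of $f$
hardly moves when a few more coordinates are fixed, and we prove that this does
give such tails (Theorem \ref{deviation}). The point is that Turturean's
inequality is linear in the density of each of its two sets, so that one of them
may be exponentially small.

\section{Preliminaries}

For $x,y\in\Omega_n$ let $\Delta(x,y)$ be the set of coordinates where $x$ and $y$
differ, and let $x^i$ be $x$ with its $i$th coordinate flipped. For
$v\in[0,\infty)^n$ and $J\subset\{1,\dots,n\}$ we put $v(J)=\sum_{i\in J}v(i)$.

A \emph{subcube} $C$ is obtained by fixing some coordinates. Their number is its
codimension, and the other coordinates are \emph{free}. We write $\PP_C$ and
$\E_C$ for the uniform measure on $C$. Every subcube is itself a cube, so our
statements about $\Omega_n$ also apply to subcubes.

We assume that decision trees never read a coordinate twice, and identify each
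node with the subcube of the inputs which reach it. Let $i(C)$ be the coordinate
read at an inner node $C$, and $J(x)$ the set of coordinates read on input $x$.
Exchanging the order of summation gives, for every function $\varphi$,
\begin{equation}\label{nodes}
\sum_{C\text{ inner}}\PP(C)\,\E_C\,\varphi\big(x,i(C)\big)
=\E\sum_{i\in J(x)}\varphi(x,i).
\end{equation}

A (fractional) \emph{certificate} for $f\colon\Omega_n\to\mathbb R$ at $x$ is a
vector $\lambda_x\in[0,\infty)^n$ such that
\[
|f(x)-f(y)|\le\lambda_x\big(\Delta(x,y)\big),\qquad y\in\Omega_n .
\]
Its \emph{cost} is $\|\lambda_x\|_1$. We say that $f$ is \emph{$K$-certified},
where $K\ge1$, if it has a certificate of cost at most $K$ at every point. This
property passes to $1-f$ and to the restrictions of $f$ to subcubes.

Let $C'\subset C$ be the subcube obtained by fixing a set $J$ of free coordinates
of $C$. If $x$ is uniform on $C$ and we overwrite its coordinates in $J$ with the
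fixed values, we get a uniform point $x'$ of $C'$ with $\Delta(x,x')\subset J$.
Hence
\begin{equation}\label{overwrite}
|\E_{C'}f-\E_Cf|\le\sum_{i\in J}\E_C\,\lambda_x(i).
\end{equation}

We use two results on certificates. The first is due to Agarwal and Ben-David,
and we quote it from \cite[Fact 2.4]{BDST2}.

\begin{lemma}\label{ABD}
There is an absolute constant $c_0\in\mathbb N$ such that every
$f\colon\Omega_n\to[0,1]$ of degree at most $d$, $d\ge1$, is $c_0d^2$-certified.
\end{lemma}

\noindent The second is Turturean's certificate inequality
\cite[Theorem 5.4]{Tu}, in the form proved in \cite[Lemma 4]{HMP} (see also
\cite[Lemma 2.5]{BDST2}). It is the one deep result on which we rely.

\begin{lemma}\label{Tur}
Let $G\colon\Omega_n\to\{0,1\}$. For $b=0,1$ let $U_b\subset G^{-1}(b)$ be
nonempty, and suppose that $G$ has a certificate of cost at most $\gamma_b$ at
every point of $U_b$. Then there is a coordinate $i$ with
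\[
\PP\big(G(x)\ne G(x^i)\big)\ge\frac{\PP(U_0)\,\PP(U_1)}{\gamma_0\gamma_1}.
\]
\end{lemma}

Now consider a quantum algorithm which makes $T\ge1$ queries to $x\in\Omega_n$.
The probability of any event observed after at most $T$ queries is a polynomial in
$x$ of degree at most $2T$ \cite{BBCMW}. This applies in particular to the
acceptance probability $p(x)$. Let $w_{t,x}(i)$ be the probability that measuring
the address register just before the $t$th query gives $i$, and define the
\emph{query weights}
\[
W_x=\sum_{t=1}^Tw_{t,x},\qquad \|W_x\|_1\le T .
\]
By the hybrid argument of Bennett, Bernstein, Brassard and Vazirani \cite{BBBV},
the final states on inputs $x$ and $y$ are at distance at most
$2\sum_t w_{t,x}(\Delta(x,y))^{1/2}$. With the Cauchy--Schwarz inequality this
gives
\[
|p(x)-p(y)|\le4\big(T\,W_x(\Delta(x,y))\big)^{1/2}.
\]
For $C'$, $C$ and $J$ as in \eqref{overwrite}, Jensen's inequality then yields
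\begin{equation}\label{qoverwrite}
|\E_{C'}p-\E_Cp|\le4\Big(T\sum_{i\in J}\E_C\,W_x(i)\Big)^{1/2}.
\end{equation}

Quantum circuits are built from a fixed standard finite universal gate set which
contains the Hadamard, Toffoli and NOT gates. An \emph{oracle circuit} $A$ may
also contain query gates $|a,b\rangle\mapsto|a,b\oplus O(a)\rangle$. Its size $s$
is the length of its description, so its acceptance probability $p_A(O)$ depends
only on the values of $O$ at addresses of length at most $s$.

A promise problem is a pair of disjoint sets of strings, the yes and the no
instances. It belongs to $\pBQP^O$ if there is a polynomial time map
$u\mapsto A_u$ to oracle circuits such that $p_{A_u}(O)\ge2/3$ for all yes
instances and $p_{A_u}(O)\le1/3$ for all no instances. The classes $\pBPP^O$ and
$\pP^O$ are defined in the same way by probabilistic and deterministic oracle
machines with a polynomial clock.

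\section{The limits of classical simulation}

Two elementary examples show what can be expected. The first says that the depth
in Problem \ref{P1} is at least linear in $\log(1/\delta)$. The second says that a
bound $\eta$ on the variance and on all influences cannot guarantee an error
probability below $\eta/2$.

\begin{theorem}\label{limits}
Let $d,k\in\mathbb N$.
\begin{itemize}
\item[\rm(i)] If $\eps<1/4$ and $\delta<2^{-k}$, then $\DT(d,\eps,\delta)>dk/2$.
\item[\rm(ii)] There is $f\colon\Omega_d\to\{0,1\}$ whose variance and whose
influences $\E(f(x)-f(x^i))^2$ are at most $2^{1-d}$, while
$\PP(|f-a|\ge1/2)\ge2^{-d}$ for every $a\in\mathbb R$.
\end{itemize}
\end{theorem}

\begin{proof}
(i) Let $f$ be the average of the $\{0,1\}$-valued parities of $k$ disjoint blocks
of $d$ bits. At a leaf of a tree of depth at most $dk/2$, the number $m$ of blocks
which have not been read completely is at least $k/2$. On this leaf their parities
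are independent fair bits. The events that all of them are $0$ and that all of
them are $1$ both have conditional probability $2^{-m}\ge2^{-k}$, and the
corresponding values of $f$ differ by at least $1/2$. One of these values is
therefore at distance at least $1/4$ from the label of the leaf.

(ii) Take $f(x)=x_1\cdots x_d$.
\end{proof}

\section{The Aaronson--Ambainis theorem revisited}

In this section we solve Problem \ref{P1} for all $K$-certified functions. For
$k\in\mathbb N$ and $0<\eps\le1$ we use the abbreviation
\begin{equation}\label{defD}
D=D(K,k,\eps)=2^{12}K^3k^2\eps^{-4}.
\end{equation}

\subsection{Large deviations}

The following theorem turns a rare deviation into a deviation of the mean.

\begin{theorem}\label{deviation}
Let $f\colon\Omega_n\to[0,1]$ be $K$-certified, and suppose that
\[
\PP\big(f>\E f+\eps\big)\ge2^{-k}.
\]
Then there is a subcube $C$ of codimension at most $D$ with
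$\E_Cf>\E f+\eps/4$.
\end{theorem}

\noindent As in \cite{Tu,HMP}, we first round $f$ at a threshold. Here the total
influence of the rounded function has to be small in comparison with the measure
of the rare set. For this reason we look for the threshold in a window where the
tail of $f$ decays slowly.

\begin{lemma}\label{rounding}
Under the assumptions of Theorem \ref{deviation}, let
$U_0=\{f\le\E f+\eps/2\}$. There are a function $G\colon\Omega_n\to\{0,1\}$ and a
nonempty set $U_1$ such that $G=0$ on $U_0$, $G=1$ on $U_1$, and
\begin{itemize}
\item[\rm(i)] $\displaystyle\sum_{i=1}^n\PP\big(G(x)\ne G(x^i)\big)
\le\frac{32Kk}{\eps}\,\PP(U_1)$;
\item[\rm(ii)] $G$ has certificates of cost at most $\gamma_0=4K/\eps$ on $U_0$,
and of cost at most $\gamma_1=8Kk/\eps$ on $U_1$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mu(s)=\PP(f>s)$ and $h=\eps/(4k)$, and put $s_j=\E f+3\eps/4+jh$ for
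$0\le j\le k$. Since $s_k=\E f+\eps$, all $\mu(s_j)$ are positive and
\[
\prod_{j=0}^{k-1}\frac{\mu(s_j)}{\mu(s_{j+1})}=\frac{\mu(s_0)}{\mu(s_k)}\le2^k .
\]
So there is $s\in\{s_0,\dots,s_{k-1}\}$ with $\mu(s)\le2\mu(s+h)$. Put
$U_1=\{f>s+h\}$, and $G_r=\one_{\{f>r\}}$ for $s\le r\le s+h/2$. Then $G_r=0$ on
$U_0$ and $G_r=1$ on $U_1$.

Let $(\lambda_x)$ be certificates for $f$ of cost at most $K$. The pairs $(x,x^i)$
and $(x^i,x)$ have the same distribution, so
\[
\PP\big(G_r(x)\ne G_r(x^i)\big)=2\,\PP\big(f(x^i)\le r<f(x)\big).
\]
For fixed $x$ and $i$, the set of all $r\ge s$ with $f(x^i)\le r<f(x)$ is empty
unless $f(x)>s$, and it has length at most $\lambda_x(i)$. Therefore
\[
\int_s^{s+h/2}\sum_{i=1}^n\PP\big(G_r(x)\ne G_r(x^i)\big)\,dr
\le2K\mu(s)\le4K\,\PP(U_1).
\]
For some $r$ the integrand is at most $8K\PP(U_1)/h$, and $G=G_r$ satisfies (i).

If $x\in U_0$ and $G(y)=1$, then $\lambda_x(\Delta(x,y))\ge f(y)-f(x)\ge\eps/4$.
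If $x\in U_1$ and $G(y)=0$, then $\lambda_x(\Delta(x,y))\ge f(x)-f(y)\ge h/2$.
Thus $4\lambda_x/\eps$ and $2\lambda_x/h$, respectively, are the certificates
required in (ii).
\end{proof}

\noindent We now grow a tree by reading influential coordinates, as in
\cite{AA,HMP}, but we average its depth over $U_1$ only.

\begin{proof}[Proof of Theorem \ref{deviation}]
Take $G$, $U_0$, $U_1$, $\gamma_0$, $\gamma_1$ from Lemma \ref{rounding}. Starting
from $\Omega_n$, declare a node $C$ to be a leaf if
\[
\PP_C(U_1)=0\qquad\text{or}\qquad\PP_C(U_0)<\eps/4 .
\]
At any other node, Lemma \ref{Tur}, applied on $C$ to the sets $U_b\cap C$, gives a
free coordinate $i(C)$ with
\[
\PP_C\big(G(x)\ne G(x^{i(C)})\big)\ge\frac{\eps}{4\gamma_0\gamma_1}\,\PP_C(U_1),
\]
and the tree reads this coordinate. Multiply by $\PP(C)$, sum over the inner
nodes, and use \eqref{nodes} on both sides. Together with Lemma
\ref{rounding}(i) this gives
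\[
\frac{\eps}{4\gamma_0\gamma_1}\,\E\big[\one_{U_1}(x)\,|J(x)|\big]
\le\E\sum_{i\in J(x)}\one_{\{G(x)\ne G(x^i)\}}
\le\frac{32Kk}{\eps}\,\PP(U_1).
\]
Dividing by $\PP(U_1)$, we find $x\in U_1$ with
\[
|J(x)|\le\frac{128\,Kk\,\gamma_0\gamma_1}{\eps^2}=D .
\]
Let $C$ be the leaf which contains $x$. It has codimension at most $D$ and meets
$U_1$, so $\PP_C(U_0)<\eps/4$. The number $t=\E f+\eps/2$ lies in $(0,1)$, because
$f$ takes values above it. Since $f>t$ outside $U_0$,
\[
\E_Cf>t\,(1-\eps/4)\ge t-\eps/4=\E f+\eps/4. \qedhere
\]
\end{proof}

\noindent Applying Theorem \ref{deviation} to $f$ and to $1-f$, we obtain the
concentration criterion which will serve as our stopping condition. Criteria of
this kind are connected with the presampling method in cryptography; see
\cite{Un,GLLZ}.

\begin{corollary}\label{criterion}
Let $f\colon\Omega_n\to[0,1]$ be $K$-certified. If $|\E_Cf-\E f|\le\eps/4$ for
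every subcube $C$ of codimension at most $D$, then
\[
\PP\big(|f-\E f|>\eps\big)<2^{1-k}.
\]
\end{corollary}

\subsection{Exponentially small error}

The next result solves Problem \ref{P1}.

\begin{theorem}\label{tree}
Let $f\colon\Omega_n\to[0,1]$ be $K$-certified, $k\in\mathbb N$ and $0<\eps\le1$.
There is a decision tree $g$ of depth $O(K^4k^3\eps^{-5})$ such that
\[
\PP\big(|f-g|>\eps\big)\le2^{-k}.
\]
In particular, $\DT(d,\eps,2^{-k})=O(d^8k^3\eps^{-5})$. The implied constants are
absolute.
\end{theorem}

\noindent One more lemma is needed, which bounds the depth of a greedy tree.

\begin{lemma}\label{greedy}
Let $v_x\in[0,\infty)^n$, $x\in\Omega_n$, satisfy $\|v_x\|_1\le V$, and let
$\eta>0$. Suppose that a decision tree satisfies $\E_C\,v_x(i(C))\ge\eta$ at every
inner node $C$. Then for each $k\in\mathbb N$
\[
\PP\big(|J(x)|>k\lceil2V/\eta\rceil\big)\le2^{-k}.
\]
\end{lemma}

\begin{proof}
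Put $L=\lceil2V/\eta\rceil$. By \eqref{nodes},
\[
\eta\,\E|J(x)|=\eta\sum_{C\text{ inner}}\PP(C)\le\E\,v_x\big(J(x)\big)\le V,
\]
so more than $L$ coordinates are read with probability at most $1/2$. The same
holds for the subtree below any node, conditionally on reaching that node.
Applying this to the inner nodes at depth $jL$, we get
\[
\PP\big(|J(x)|>(j+1)L\big)\le\tfrac12\,\PP\big(|J(x)|>jL\big),
\]
and the claim follows by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tree}]
Fix certificates $(\lambda_x)$ of cost at most $K$, and let $\eta=\eps/(4D)$. At a
node $C$, read a free coordinate $i$ with $\E_C\lambda_x(i)\ge\eta$ if there is
one. Otherwise make $C$ a leaf with label $\E_Cf$.

Let $C$ be a leaf. By \eqref{overwrite}, fixing at most $D$ further coordinates
changes $\E_Cf$ by at most $D\eta=\eps/4$. Corollary \ref{criterion}, applied on
$C$, gives
\[
\PP_C\big(|f-\E_Cf|>\eps\big)<2^{1-k}.
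\]
Now cut the tree at depth $k\lceil2K/\eta\rceil=O(K^4k^3\eps^{-5})$, and label the
new leaves by $0$. By Lemma \ref{greedy} they have total measure at most $2^{-k}$.
So the error probability is at most $3\cdot2^{-k}$, and it remains to replace $k$
by $k+2$. The statement on polynomials follows from Lemma \ref{ABD}.
\end{proof}

\noindent By Theorem \ref{limits}, the best exponent of $k$ lies between $1$ and
$3$; we do not determine it. The following consequence says that an exponential
quantum speedup on the typical instances of a promise needs a promise of doubly
exponentially small density.

\begin{corollary}\label{partial}
Let $S\subset\Omega_n$ have density $\sigma>0$, and let $F\colon S\to\{0,1\}$ be
computed with error at most $1/3$ by a quantum algorithm making $Q\ge1$ queries.
For every $0<\alpha<1$ there is a decision tree of depth
\[
O\Big(Q^8\log^3\frac{2}{\alpha\sigma}\Big)
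\]
which agrees with $F$ on all but a fraction $\alpha$ of $S$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{tree} to the acceptance probability, with $\eps=1/7$ and
$k=\lceil\log_2(1/(\alpha\sigma))\rceil$, and round the labels at $1/2$.
\end{proof}

\section{Quantum algorithms with a random oracle}

Problem \ref{P2} requires that the next query of the tree can be found in
polynomial time. We shall see that it suffices to estimate acceptance
probabilities of circuits without query gates.

By an \emph{estimator} we mean a randomized procedure which receives such a circuit
$B$ and numbers $m,r\in\mathbb N$ in unary, and returns a dyadic rational in
$[0,1]$. With probability at least $1-2^{-r}$ the answer must be within $1/m$ of
the acceptance probability of $B$. An estimator has no access to the oracle, and
each call uses fresh randomness.

\begin{lemma}\label{estimator}
There is an estimator which runs in quantum polynomial time. If $\pBPP=\pBQP$,
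there is one which runs in classical probabilistic polynomial time.
\end{lemma}

\begin{proof}
We may assume that $m$ and $r$ are powers of two. For the first statement, run $B$
independently $2m^2r$ times and return the frequency of acceptance; Hoeffding's
inequality bounds the error.

Let $q$ be the acceptance probability of $B$. Given $B$, $j$, and $m$ in unary, the
problem of distinguishing $q\ge(j+1)/m$ from $q\le j/m$ is in $\pBQP$. If it is in
$\pBPP$, run the classical algorithm for $j=0,\dots,m-1$, each time with error at
most $2^{-r}/m$. Unless an error occurs, the number of positive answers lies
between $\lfloor mq\rfloor$ and $\lceil mq\rceil$. Return this number divided
by $m$.
\end{proof}

\subsection{Polynomial time simulation}

The algorithmic form of Theorem \ref{tree} is as follows.

\begin{theorem}\label{efficient}
There is a deterministic classical algorithm $\Sim$, with access to an estimator
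and classical access to $O$, which has the following properties. Its input is an
oracle circuit $A$ of size $s$ with at most $T$ query gates, $1\le T\le s$,
together with $k$ and $1/\eps\in\mathbb N$. It runs in time polynomial in $s$, $k$
and $1/\eps$, and it reads $O(T^8k^3\eps^{-6})$ bits of the oracle, all at
addresses of length at most $s$. Its output is a dyadic rational
$\tilde p\in[0,1]$ with
\[
\Pr\big(|\tilde p-p_A(O)|>\eps\big)\le2^{-k},
\]
where the probability is over the random oracle and the randomness of the
estimator.
\end{theorem}

\noindent We choose the queries according to their average query weights; the use
of these weights for simulation follows \cite{BDST1}. Let $x\in\Omega_n$ be the
restriction of $O$ to the addresses of length at most $s$, and write
$p(x)=p_A(O)$. We encode an address $a$ by the string $a10^{s-|a|}$ of length
$\ell=s+1$. For a subcube $C$ and a string $u$ of length at most $\ell$, put
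\[
\omega_C(u)=\sum_{i}\E_C\,W_x(i),
\]
where $i$ runs over the addresses whose code begins with $u$. Subcubes are
presented by the list of their fixed coordinates and values. The next lemma uses
the standard replacement of a random oracle by a $2T$-wise independent one
\cite{Zh}.

\begin{lemma}\label{averages}
From $A$, $C$ and $u$ one can construct in polynomial time circuits
$B_0,B_1,\dots,B_T$ without query gates such that $B_0$ accepts with probability
$\E_Cp$, and the acceptance probabilities of $B_1,\dots,B_T$ add up to
$\omega_C(u)$.
\end{lemma}

\begin{proof}
The functions $p(x)$ and $w_{t,x}(i)$ have degree at most $2T$ in $x$. So their
means over $C$ do not change if the free coordinates are uniform and only
$2T$-wise independent. Such coordinates are given by the first bit of $h(i)$, where
$h$ is a uniformly random polynomial of degree less than $2T$ over
$\mathbb F_{2^\ell}$, and $i$ is identified with its code.

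The circuit $B_0$ chooses the coefficients of $h$ with Hadamard gates, and runs
$A$. It answers each query reversibly, from the list if the address is fixed in
$C$, and from $h$ otherwise. For $t\ge1$ the circuit $B_t$ does the same, stops
before the $t$th query, and accepts if the code of the address begins with $u$.
(It rejects if there is no $t$th query.)
\end{proof}

\begin{proof}[Proof of Theorem \ref{efficient}]
It suffices to achieve accuracy $2\eps$ with error probability $2^{2-k}$, for then
we can run the algorithm with $\eps/2$ and $k+2$. By Lemma \ref{ABD}, $p$ is
$K$-certified with $K=4c_0T^2$. Take $D$ from \eqref{defD} and put
\[
\eta=\frac{\eps^2}{256\,TD},\qquad
N=k\lceil4T/\eta\rceil=O(T^8k^3\eps^{-6}).
\]

\emph{The algorithm.} It keeps the subcube $C$ given by the bits read so far,
initially $\Omega_n$, and works in rounds. In each round it builds lists
$L_0,\dots,L_\ell$ of strings. The list $L_0$ consists of the empty string. For
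every extension $u$ of a member of $L_j$ by one bit, the algorithm estimates
$\omega_C(u)$ to within $\eta/4$, by estimating each of the $T$ terms in Lemma
\ref{averages} to within $\eta/(4T)$. It puts $u$ into $L_{j+1}$ if the estimate is
at least $3\eta/4$. If a list gets more than $2T/\eta$ members, it gives up and
outputs $0$.

If $L_\ell$ contains the code of a free coordinate of $C$, the algorithm reads the
first such coordinate and starts a new round, unless it has already read $N$ bits,
in which case it gives up. If $L_\ell$ contains no such code, it stops and outputs
an estimate of $\E_Cp$ to within $\eps$.

The number of calls to the estimator is bounded by a polynomial in $s$, $k$ and
$1/\eps$. Hence, with $r$ of polynomial size, all answers have the requested
accuracy except with probability $2^{-k}$. The bounds on the time and on the
number of bits read are clear.

\emph{The analysis.} Replace every inaccurate answer of the estimator by the exact
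value. This changes the run with probability at most $2^{-k}$. The distribution of
an answer depends only on the request. We may therefore draw in advance, and
independently of $x$, an answer for each call number and each possible request.
Fix such a table of accurate answers. Without the bound $N$, the algorithm is now
a deterministic decision tree, and the following holds at each node $C$.

Every string $u$ in one of the lists has $\omega_C(u)\ge\eta/2$. The values of
$\omega_C$ on the strings of a given length add up to at most $T$, so no list is
too long. Moreover, every coordinate $i$ which is read has
$\E_CW_x(i)\ge\eta/2$. By Lemma \ref{greedy}, the tree reads more than $N$ bits
with probability at most $2^{-k}$.

Conversely, if $\E_CW_x(i)\ge\eta$, then $\omega_C(u)\ge\eta$ for all prefixes $u$
of the code of $i$, so this code belongs to $L_\ell$. Hence at a leaf $C$ every
free coordinate has $\E_CW_x(i)<\eta$. By \eqref{qoverwrite}, fixing at most $D$
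further coordinates changes $\E_Cp$ by at most
\[
4\,(TD\eta)^{1/2}=\eps/4 .
\]
Corollary \ref{criterion}, applied on $C$, shows that $|p(x)-\E_Cp|\le\eps$ outside
a subset of $C$ of relative measure less than $2^{1-k}$. The output at this leaf is
within $\eps$ of $\E_Cp$.

Altogether $|\tilde p-p(x)|\le2\eps$ except with probability
$2^{-k}+2^{-k}+2^{1-k}=2^{2-k}$.
\end{proof}

\noindent Since the cost is polynomial in $k$, we can afford a union bound over
exponentially many circuits.

\begin{corollary}\label{uniform}
Let $m,s,k,1/\eps\in\mathbb N$. There is a quantum algorithm $B$, uniform in these
parameters and running in time polynomial in them, which queries the oracle only
classically and has the following property. For every family
$(A_z)_{z\in\{0,1\}^m}$ of oracle circuits of size at most $s$, all oracles outside
a set of measure $2^{-k}$ satisfy
\[
\max_z\big|\Pr\big(B^O\text{ accepts }A_z\big)-p_{A_z}(O)\big|\le\eps .
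\]
\end{corollary}

\begin{proof}
Run $\Sim$ with the quantum estimator, with accuracy $\eps/2$ and with the
parameter $k+m+\lceil\log_2(2/\eps)\rceil$, and accept with probability $\tilde p$.
Let $e_z(O)$ be the probability, for fixed $O$, that $\Sim$ misses this accuracy on
$A_z$. By Markov's inequality, $e_z(O)>\eps/2$ only on a set of oracles of measure
at most $2^{-k-m}$. Take the union of these sets over $z$.
\end{proof}

\noindent Here the input $z$ may be chosen as an arbitrary function of the oracle.
So if two distributions on classical strings, generated from a random oracle in
any way, can be distinguished efficiently with superposition queries, then they
can be distinguished by an efficient quantum algorithm with classical queries. The
advantage drops by at most $2\eps+2^{1-k}$.

\subsection{The Fortnow--Rogers question revisited}

We can now solve Problem \ref{P2}.

\begin{theorem}\label{main}
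For almost every oracle $O$, each problem in $\pBQP^O$ is solved, on all of its
instances, by a bounded error quantum polynomial time algorithm which queries $O$
only classically. Moreover, the following are equivalent:
\begin{itemize}
\item[\rm(a)] $\pBPP=\pBQP$;
\item[\rm(b)] $\pP^O=\pBQP^O$ for almost every $O$;
\item[\rm(c)] $\pBPP^O=\pBQP^O$ for all $O$ in a set which is not null.
\end{itemize}
\end{theorem}

\begin{proof}
Fix a polynomial time map $u\mapsto A_u$. On input $u$, run $\Sim$ on $A_u$ with
the quantum estimator, with $\eps=1/7$ and $k=2|u|+1$. Let $e_u(O)$ be the
probability, for fixed $O$, that $|\tilde p-p_{A_u}(O)|>1/7$. By Theorem
\ref{efficient} and Markov's inequality,
\[
\sum_{u}\PP\big(e_u(O)>1/3\big)\le3\sum_{j=0}^\infty2^j\,2^{-2j-1}<\infty .
\]
By the Borel--Cantelli lemma, almost every $O$ satisfies $e_u(O)\le1/3$ for all but
finitely many $u$. There are only countably many maps $u\mapsto A_u$, so almost
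every $O$ has this property for all of them at once. For such an $O$ and a problem
in $\pBQP^O$, accept if $\tilde p\ge1/2$, and treat the finitely many exceptional
instances by a table. This proves the first statement.

(a)$\Rightarrow$(b). By Lemma \ref{estimator} we may use a classical estimator.
If $A_u$ has size $s$, let the estimator take its coins from
$O(0^{s+1}),O(0^{s+2}),\dots$, in the manner of \cite{BG}. These bits are
independent of the bits at addresses of length at most $s$, which are the only
ones that $A_u$ or $\Sim$ can read. We obtain a deterministic polynomial time
oracle machine whose output $\tilde p_u(O)$ satisfies
\[
\PP\big(|\tilde p_u(O)-p_{A_u}(O)|>1/7\big)\le2^{-2|u|-1}.
\]
As before, for almost every $O$ and every map $u\mapsto A_u$,
\begin{equation}\label{allinputs}
|\tilde p_u(O)-p_{A_u}(O)|\le1/7\qquad\text{for all but finitely many }u,
\end{equation}
and (b) follows.

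(b)$\Rightarrow$(c) is clear, since $\pP^O\subset\pBPP^O\subset\pBQP^O$.

(c)$\Rightarrow$(a). This is the known direction, and we recall the argument. Let
$\Pi\in\pBQP$. There are countably many probabilistic oracle machines, so by (c)
one of them, say $M$, solves $\Pi$ for all oracles in a set $E$ which is not null.
We may take for $E$ the set of all oracles for which $M$ solves $\Pi$; it is
closed, hence of positive measure. By the Lebesgue density theorem we can fix
finitely many bits of the oracle so that the conditional measure of $E$ is at least
$9/10$. Run $M$ with these bits built in, and answer every other query by a coin
toss, which is stored for later use. On each instance of $\Pi$ the result is
correct with probability at least $\frac9{10}\cdot\frac23=\frac35$. Hence
$\Pi\in\pBPP$.
\end{proof}

\noindent For languages, Theorem \ref{main} takes the following form, which
contains the worst case version of \eqref{AAimp}.

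\begin{corollary}\label{languages}
If $\BPP\neq\BQP$, then $\cP^O\neq\BQP^O$ for almost every $O$. If $\pBPP=\pBQP$,
and in particular if $\cP=\cP^{\#\cP}$, then for almost every $O$
\[
\cP^O=\BQP^O\qquad\text{and}\qquad\mathsf{NP}^O=\mathsf{QCMA}^O .
\]
\end{corollary}

\begin{proof}
The first statement is the known direction: apply the proof of
(c)$\Rightarrow$(a) to a language. Acceptance probabilities of quantum circuits can
be approximated in $\cP^{\#\cP}$ \cite{BV}, so $\cP=\cP^{\#\cP}$ implies (a). Under
(a), the equality $\cP^O=\BQP^O$ is part of (b). For the last equality, apply
\eqref{allinputs} to a $\mathsf{QCMA}^O$ verifier, with $u$ running over the pairs
of an instance and a classical witness. Accepting when $\tilde p_u(O)\ge1/2$ gives
a deterministic verifier which is correct on all but finitely many instances, and
these are again treated by a table.
\end{proof}

\end{document}
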